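# Massless Gibbs measures on the Heisenberg group and the Ricci flow in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract:** *We consider the Gibbs measure on the two-dimensional lattice with spins in the Heisenberg group and a left-invariant quadratic interaction. At every sufficiently low temperature we prove that its two-point function is given at all scales by the Ricci flow, up to a factor close to one. In particular, the mean square Carnot–Carathéodory distance between two spins at lattice distance $r$ is of order $(\log r)^{2/3}$, whereas for abelian spins it is of order $\log r$.*

## 1. Introduction

Inglis and Papageorgiou [IP1] proved logarithmic Sobolev inequalities for Gibbs measures with spins in the Heisenberg group $\mathbb H$. Later work has treated more general interactions and other nilpotent groups (see [IP2], [KP], [BQZZ]). In these results each spin is confined by a phase and the coupling is weak, so that the Gibbs measure behaves much like a product measure. Our aim is to understand the opposite situation, in which there is no phase and the interaction is a quadratic function of $g_i^{-1}g_j$. The whole group then acts as a symmetry, and the question is whether its non-commutativity is visible at large distances.

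For real spins this model is the Gaussian free field. For spins in a curved manifold it is a nonlinear sigma model. Friedan's one-loop computation [Fr] predicts that, in two dimensions, the effective metric at scale $r$ is obtained by running the Ricci flow for a time proportional to $\log r$. For $\mathbb H$ the perturbative computation is carried out in [BY] and [Kh].

For spheres the flow becomes extinct in finite time and one expects a mass gap. There has been major recent progress on this problem ([OAI], [Li], and the account in [RR]). On $\mathbb H$ the flow exists for all time [IJ], so the prediction concerns infinitely many scales at one fixed temperature. Seiler [Sei] has asked, for hyperbolic targets, whether predictions of this kind can be justified. For $\mathbb H$ we know of no result beyond perturbation theory. We prove the prediction at low temperature. The resulting exponent $2/3$ is also familiar from two-dimensional driven diffusive systems ([Yau], [CMT]).

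Given one horizontal coordinate of the spins, the other two coordinates form a Gaussian field in a random environment. Conditioning of this sort is used for other models in [SZ] and [BS]. Our environment is a lattice analogue of a divergence-free drift. When the stream function is a prescribed Gaussian free field, such drifts are analysed in [CHT], [CMOW] and [ABK]. From [ABK] we borrow the idea of coarse-graining across long windows of scales. The use of primal and dual subadditive energies, with their gap controlled by the failure of additivity, goes back to [AS].

Here, however, the law of the environment is itself the unknown. It is not Gaussian, and no mixing property is available. We replace these inputs by two new ones. The first is a concentration inequality showing that the environment looks like a sample of the Gaussian field which it generates. The second is a convex Lyapunov function, which prevents errors from accumulating in the neutral directions of the flow.

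## 2. The Ricci flow on the Heisenberg group

We realise $\mathbb H$ as $\mathbb R^3$ with the product
$$(x,y,z)(x',y',z')=\big(x+x',\,y+y',\,z+z'+\tfrac12(xy'-yx')\big).$$
Its Haar measure is Lebesgue measure. The Carnot–Carathéodory distance $d$ is left invariant, and the distance from the identity to $(x,y,z)$ is comparable to $|x|+|y|+|z|^{1/2}$. For $R\in O(2)$, the map $(x,y,z)\mapsto(R(x,y),z\det R)$ is an automorphism.

For $\lambda>0$ consider the left-invariant metrics
$$A\,(dx^2+dy^2)+B\lambda^2\big(dz-\tfrac12(x\,dy-y\,dx)\big)^2 .$$
The Ricci flow with velocity $-\frac1{2\pi}\mathrm{Ric}$ reduces to
$$A'=\frac{\lambda^2B}{4\pi A},\qquad B'=-\frac{\lambda^2B^2}{4\pi A^2}.$$
Starting from $A=B=1$, the solution at time $\log r$ is $B=1/A$ and
$$A(r)=\Big(1+\frac{3\lambda^2}{4\pi}\log r\Big)^{1/3}.\tag{2.1}$$

## 3. Lattice setting and main result

***The Lattice:*** Let $\Lambda=(\mathbb Z/L\mathbb Z)^2$, where $L\ge4$ is a power of two. For $k\in\frac{2\pi}L\mathbb Z^2\cap(-\pi,\pi]^2$ put $e_k(j)=e^{\mathrm ik\cdot j}$ and $\omega(k)=4\sin^2\frac{k_1}2+4\sin^2\frac{k_2}2$.

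***The Configuration Space:*** A configuration is a family $g_i=(x_i,y_i,z_i)\in\mathbb H$, $i\in\Lambda$, with $g_0$ equal to the identity. We write $\hat x(k)=L^{-1}\sum_jx_je_{-k}(j)$.

***The Gibbs Measure:*** Let $|(x,y,z)|_\lambda^2=x^2+y^2+\lambda^2z^2$ and
$$\nu(dg)=\frac1Z\exp\Big(-\frac12\sum_{i\sim j}|g_i^{-1}g_j|_\lambda^2\Big)\prod_{i\ne0}dg_i ,$$
where the sum is over nearest neighbour edges. A dilation turns the Hamiltonian into $\frac1{2\lambda^2}\sum|g_i^{-1}g_j|_1^2$, so $\lambda^2$ is the temperature.

Our main result is as follows.

**Theorem 3.1.** *There are absolute constants $\lambda_0,C>0$ such that, for all $0<\lambda\le\lambda_0$, all $L$ and all $k\ne0$,*
$$\Big|\,A(2\pi/|k|)\,\omega(k)\,\nu|\hat x(k)|^2-1\Big|\le C\lambda^{1/12}.$$

By symmetry the same holds for $y$. In position space we obtain the following.

**Corollary 3.2.** *Let $\lambda$ be sufficiently small and let $i\neq j$ be at lattice distance $r$. Then, with absolute constants,*
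$$\nu(x_i-x_j)^2=\big(1+O(\lambda^{1/12})\big)\frac2{\lambda^2}\big(A(r)^2-1\big)+O(1).$$
*If $\log r\ge\lambda^{-2}$, then*
$$c\,(\lambda^{-1}\log r)^{2/3}\le\nu\, d(g_i,g_j)^2\le C\,(\lambda^{-1}\log r)^{2/3}.$$

**Remark 3.3.** The temperature is fixed and there is no upper restriction on $r$ or $L$. We do not treat large $\lambda$, and we do not prove that $\nu(x_i-x_j)^2/(\log r)^{2/3}$ has a limit. Testing on the lowest Fourier mode shows that a spectral gap or logarithmic Sobolev inequality for $\nu$, with respect to the sub-gradient, must have constant at least $cL^2/A(L)$. We leave the matching upper bound open.

## 4. Results for the conditional measure

Throughout, $\lambda\le1$, and $c,C$ denote positive absolute constants. For a symmetric matrix we write $\mathbf m[p]=\bar p\cdot\mathbf mp$.

We attach to each site $i$ the two edges from $i$ to $i+\mathbf e_1$ and $i+\mathbf e_2$. A field on edges is then an $\mathbb R^2$-valued function of the site. Let $\nabla^+=\nabla$ be the forward gradient, and let
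$$\nabla^-u(i)=\big(u(i)-u(i-\mathbf e_2),\ u(i-\mathbf e_1)-u(i)\big).$$
Summation by parts gives $\sum\nabla^+u\cdot\nabla^-u'=0$.

A *square* is a dyadic square of side at most $L/2$, regarded as a subset of $\mathbb Z^2$. On a square $Q$, or on $Q=\Lambda$, we use the following notation:

- $\langle u\rangle=\langle u\rangle_Q=u_Q$ is the average, and $\|\cdot\|_p$ is the normalised $L^p$ norm;
- $|F|_Q=(\sum_Q|F|^2)^{1/2}$;
- $\operatorname{osc}_Qu$ is the oscillation over the endpoints of the edges attached to $Q$;
- if $Q$ is tiled by smaller squares $T$, called *cells*, then $u^\flat$ equals $u_T$ on each cell, and $u^c=u^\flat-u_Q$.

If $Q$ has side $\ell$ and $S$ is one of its quarters, the standard Sobolev and resistance bounds give
$$|u_S-u_Q|+\|u-u_Q\|_4\le C|\nabla u|_Q,\qquad \operatorname{osc}_Qu\le C\sqrt{\log2\ell}\,|\nabla u|_Q.\tag{4.1}$$
For a functional $\Phi$, let $\operatorname{Lip}_Q\Phi$ be its Lipschitz constant for the seminorm $|\nabla u|_Q$.

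Put $v=\lambda(z-xy/2)$. For any two sites, the vertical coordinate $\zeta_{ij}$ of $g_i^{-1}g_j$ satisfies
$$\lambda\zeta_{ij}=v_j-v_i+\tfrac\lambda2(y_i+y_j)(x_j-x_i).\tag{4.2}$$
Let $y^*$ be the mean of $y$ over the endpoints of an edge. For a pair of fields $X=(X^1,X^2)$ define, edge by edge,
$$\mathbf A[X]=|X^1|^2+|X^2+\lambda y^*X^1|^2 .$$
By (4.2), the law $\gamma_y$ of $(x,v)$ given $y$ is the centred Gaussian measure with density proportional to $\exp(-\frac12\sum\mathbf A[\nabla x,\nabla v])$.

Since $\mathbf A[X]\ge|X^1|^2$, the covariance of $x$ under $\gamma_y$ is at most that of the free field. Gaussian concentration therefore gives, for $\Phi=\Phi(x)$ with $\kappa=\operatorname{Lip}_\Lambda\Phi$,
$$\gamma_ye^{\Phi-\gamma_y\Phi}\le e^{\kappa^2/2},\qquad\gamma_y(\Phi-\gamma_y\Phi)^2\le\kappa^2.\tag{4.3}$$
By (4.1) and a union bound we also have
$$\gamma_y(\operatorname{osc}_Qx)^p\le C_p(\log2\ell)^p.\tag{4.4}$$

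The next lemma is our only source of information about the law of $y$. The rotation by $\pi/4$ in its proof is reminiscent of Fernique's theorem.

**Lemma 4.1.** *If $\operatorname{Lip}_\Lambda\Phi\le\kappa$, then $\nu\exp\big(\Phi(y)-\gamma_y\Phi\big)\le e^{3\kappa^2}$, where $\gamma_y\Phi=\int\Phi(x)\,d\gamma_y$.*

*Proof.* The law of $(x,y)$ is $O(2)$-invariant. Hence $\Phi(y)-\Phi(x)$ has the same law as
$$\Phi\Big(\frac{y+x}{\sqrt2}\Big)-\Phi\Big(\frac{y-x}{\sqrt2}\Big).$$
For fixed $y$ this is an odd function of $x$ with Lipschitz constant at most $\sqrt2\kappa$. By (4.3), $\nu e^{2(\Phi(y)-\Phi(x))}\le e^{4\kappa^2}$ and $\nu e^{2(\Phi(x)-\gamma_y\Phi)}\le e^{2\kappa^2}$. Now apply the Cauchy–Schwarz inequality. ∎

In the rest of this section $y$ is fixed. Let $\Omega(X^1,X^2)=(X^2,-X^1)$. On each edge $\mathbf A$ is a $2\times2$ matrix of determinant one, so
$$\mathbf A^{-1}[X]=\mathbf A[\Omega X],\qquad \mathbf AX\cdot\Omega\mathbf AX'=X\cdot\Omega X',\qquad|X\cdot\Omega X'|^2\le\mathbf A[X]\mathbf A[X'].\tag{4.5}$$

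Let $\mathcal F_\pm(Q)$ be the space of fields $\nabla^\pm u$ which vanish outside $Q$, with $u$ finitely supported. Such a $u$ is supported in $Q$. For a constant $P=(P^1,P^2)\in\mathbb R^2\times\mathbb R^2$ define
$$\mathbf A_\pm(Q)[P]=\min_{F\in\mathcal F_\pm(Q)^2}\langle\mathbf A[P+F]\rangle_Q .$$
Let $\hat{\mathbf A}_\pm(Q)$ be the same $4\times4$ matrix for the environment $y-y_Q$, and denote its $2\times2$ blocks by $\hat{\mathbf A}^{ab}_\pm(Q)$. A linear change of variables shows that
$$\mathbf A_\pm(Q)[P]=\hat{\mathbf A}_\pm(Q)[P^1,P^2+\lambda y_QP^1].\tag{4.6}$$

**Lemma 4.2.** *Let $Q$ be tiled by cells $T$ of side $\ell$, and let $K=1+\operatorname{osc}_Qy$.*

(i) *We have $\hat{\mathbf A}^{22}_\pm(Q)\le I$, $|\hat{\mathbf A}_\pm(Q)|\le CK^2$ and $\hat{\mathbf A}^{11}_\pm(Q)\ge\hat{\mathbf A}^{22}_\mp(Q)^{-1}$.*

(ii) *If $X\in P+\mathcal F_\pm(Q)^2$ and $X'$ is constant on each cell, then*
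$$\mathbf A_\pm(Q)[P]^{1/2}\le\langle\mathbf A_\pm(T)[X']\rangle^{1/2}+\langle\mathbf A[X-X']\rangle^{1/2}.$$

(iii) *Let $q=(q^1,q^2)$ be supported in a union of disjoint squares $T$, of any sizes. Then the $L^2(\gamma_y)$ norm of $\sum(q^1\cdot\nabla x+q^2\cdot\nabla v)$ is at most*
$$\Big(\sum_T|T|\,\mathbf A_-(T)[\Omega q_T]\Big)^{1/2}+\Big(\sum\mathbf A[\Omega(q-q^\flat)]\Big)^{1/2}.$$
*In particular, for a single field $q$,*
$$\Big(\gamma_y\Big|\sum q\cdot\nabla x\Big|^2\Big)^{1/2}\le\Big(\sum_T|T|\,\hat{\mathbf A}_-^{22}(T)[q_T]\Big)^{1/2}+|q-q^\flat|_\Lambda.\tag{4.7}$$

(iv) *For any $f$ with $\sum f=0$ and any functions $W,V$,*
$$\Big|\sum fW\Big|^2\le\gamma_y\Big|\sum fx\Big|^2\cdot\sum\mathbf A[\nabla W,\nabla V].\tag{4.8}$$
*Suppose that $\phi$ and $\nabla\phi$ are supported in $Q$, where $Q=\Lambda$ is allowed, and put $\phi'=(\nabla\phi)^\flat$. There are $W,V$, supported in $Q$ together with their gradients, such that $\|W-\phi\|_2\le CK\ell\|\nabla\phi\|_2$ and*
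$$\langle\mathbf A[\nabla W,\nabla V]\rangle^{1/2}\le\langle\hat{\mathbf A}_+(T)[\phi',\lambda y^c\phi']\rangle^{1/2}+CK\|\nabla\phi-\phi'\|_2 .$$
*If $\ell=1$, then $W=\phi$.*

*Proof.* The first two bounds in (i) follow by taking $F=0$. If $X_\pm\in P_\pm+\mathcal F_\pm(Q)^2$, summation by parts gives
$$\langle X_+\cdot\Omega X_-\rangle_Q=P_+\cdot\Omega P_-.\tag{4.9}$$
By (4.5), $|P_+\cdot\Omega P_-|^2\le\hat{\mathbf A}_+(Q)[P_+]\,\hat{\mathbf A}_-(Q)[P_-]$. This gives the third bound.

For (ii), add to $X$ on each cell the minimising $F$ for the constant $X'$, and use the triangle inequality.

The variance of a linear functional under $\gamma_y$ is its squared dual norm for the energy $\sum\mathbf A[\nabla x,\nabla v]$. This is (4.8). It also shows that the variance in (iii) is at most $\sum\mathbf A^{-1}[q+F]$ for any $F$ whose components are of the form $\nabla^-u$. Using (4.5), choose $F$ on each $T$ to be optimal for $q_T$. This proves (iii).

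Finally, take $(W,V)$ to be $(\phi,-\lambda y_Q\phi)$ plus the potentials of the minimising $F$ for $(\phi',-\lambda y_Q\phi')$ on each cell. The energy bound follows from (4.6), and the bound on $W-\phi$ from the Poincaré inequality on cells. For a single site, $\mathcal F_+(T)=\{0\}$. ∎

**Lemma 4.3.** *If $Q$, which may be $\Lambda$, has side $2^m\ell$ and the cells have side $\ell$, then*
$$\gamma_y\|x^c\|_4^4\le C\big(1+m^2\langle|\hat{\mathbf A}_-^{22}(T)|^2\rangle\big).$$

*Proof.* Write $x^c=\sum_{j<m}d_j$ as a sum of dyadic martingale differences. On a square $S$ of side $2\rho$, where $\rho=2^j\ell$, the function $d_j$ is a bounded combination of differences between averages over adjacent quarters. Each such difference equals $\sum q\cdot\nabla x$ for a tent-shaped $q$ with $|q|\le1/\rho$, whose oscillation on each cell is at most $\ell/\rho^2$.

By (4.7), $\gamma_yd_j^2\le C(\langle|\hat{\mathbf A}^{22}_-(T)|\rangle_S+4^{-j})$ on $S$. As $d_j$ is Gaussian,
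$$\gamma_y\|d_j\|_4^4\le C\big(\langle|\hat{\mathbf A}^{22}_-(T)|^2\rangle_Q+16^{-j}\big).$$
Conclude by Burkholder's inequality $\|\sum d_j\|_4^2\le C\sum\|d_j\|_4^2$ and Minkowski's inequality. ∎

We shall also need a quantitative form of the div–curl lemma of Murat and Tartar. Fix a smooth bump function $\chi_0\geq0$, not identically zero, supported in the middle half of the unit square. We rescale it to $Q$.

**Lemma 4.4.** *Let $Q$ have side $\ell'$ and cells of side $\ell\le c\ell'$. If $F\perp\mathcal F_+(Q)$ and $G\perp\mathcal F_-(Q)$, then*
$$|\langle\chi_0F\cdot G\rangle|\le C\|F^\flat\|_{4/3}\|G^\flat\|_{4/3}+C(\ell/\ell')^{1/2}\|F\|_2\|G\|_2 .$$

*Proof.* Away from the boundary $G$ has no circulation, so $G=\nabla u$ there. Let $w$ be the moving average of $u$ over windows of side $\rho=\lceil\sqrt{\ell\ell'}\rceil$. On the concentric square of side $3\ell'/4$,
$$\|u-w\|_2\le C\rho\|G\|_2,\qquad\|\nabla w\|_{4/3}\le C\|G^\flat\|_{4/3}+C(\ell/\rho)\|G\|_2 .$$
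The second bound holds because only cells meeting the boundary of a window contribute to the average of $G-G^\flat$. Normalise $u$ so that $w$ has mean zero on this square. The Sobolev inequality then gives $\|w\|_4\le C\ell'\|\nabla w\|_{4/3}$.

Since $F\perp\nabla(\chi_0u)$,
$$\langle\chi_0F\cdot G\rangle=-\sum_{\mu=1,2}\langle u(\cdot+\mathbf e_\mu)F_\mu\nabla_\mu\chi_0\rangle .$$
Replacing $u(\cdot+\mathbf e_\mu)$ by $w$ costs $C(\rho/\ell')\|F\|_2\|G\|_2$. Replacing $F$ by $F^\flat$ then costs $C(\ell/\ell')\|F\|_2\|G\|_2$. What remains is at most $C\|w\|_4\|F^\flat\|_{4/3}/\ell'$. ∎

## 5. The renormalisation step

### 5.1 A Lyapunov function

We consider quadruples $D=(\mathbf a_+,\mathbf c_+,\mathbf a_-,\mathbf c_-)$ of positive $2\times2$ matrices, ordered componentwise, and write $D_\pm=\operatorname{diag}(\mathbf a_\pm,\mathbf c_\pm)$. A scalar added to $D$ means that multiple of $I$ added to each matrix. We call $D$ *admissible* if $\mathbf a_\pm\ge\mathbf c_\mp^{-1}$, and *tight* if equality holds.

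Let $t_+=(\cos\theta,\sin\theta)$ and $t_-=(-\sin\theta,\cos\theta)$. Define a vector field $\mathcal V$ by
$$\begin{aligned}\dot{\mathbf a}_\pm&=-\mathbf a_\pm+\frac1\pi\int_0^{2\pi}\frac{t_\mp\otimes t_\mp}{\mathbf c_\pm^{-1}[t_\mp]}\frac{d\theta}{\mathbf a_+[t_+]},\\ \dot{\mathbf c}_\pm&=\mathbf c_\pm-\frac1\pi\int_0^{2\pi}\frac{\mathbf c_\pm t_\pm\otimes\mathbf c_\pm t_\pm}{\mathbf a_\pm[t_\pm]}\frac{d\theta}{\mathbf a_+[t_+]}.\end{aligned}\tag{5.1}$$
Comparing $\dot{\mathbf a}_\pm$ with the derivative of $\mathbf c_\mp^{-1}$ shows that $\mathcal V$ is tangent to the tight set. It has a three-dimensional family of tight fixed points through $I$, so we cannot rely on contraction.

**Lemma 5.1.** *There are a ball $\mathcal U$ of quadruples centred at $I$ and a smooth function $\Psi$ on $\mathcal U$, with $\Psi(I)=0$, such that:*

(i) *$\Psi$ is uniformly convex, and $\Psi(D)\le\Psi(D')-c|D'-D|$ whenever $D\le D'$;*

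(ii) *$\Psi(D)\ge c|D-I|^2$ for admissible $D$;*

(iii) *$d\Psi(D)\,\mathcal V(D)\le C\max_\pm|\mathbf a_\pm\mathbf c_\mp-I|$.*

*Proof.* Set
$$\varphi_0(\mathbf m)=\frac{\operatorname{tr}\mathbf m}{2\sqrt{\det\mathbf m}}-1+\frac18(\log\det\mathbf m)^2,\qquad\varphi=\varphi_0+\frac14\log\det,$$
$$\Psi(D)=2\varphi(\mathbf a_+)+2\varphi(\mathbf c_-)+\varphi(\mathbf a_-)+\varphi(\mathbf c_+).$$
In the Hilbert–Schmidt norm, up to $O(|\mathbf h|^3)$,
$$\varphi_0(I+\mathbf h)=\tfrac14|\mathbf h|^2,\qquad\varphi(I+\mathbf h)=\tfrac14\operatorname{tr}\mathbf h+\tfrac18|\mathbf h|^2 .$$
This gives (i). It also gives (ii), because $\det\mathbf a_\pm\det\mathbf c_\mp\ge1$ for admissible $D$.

By smoothness it suffices to prove (iii) for tight $D$. Let $\mathbf a=\mathbf a_+$, and let $\mathbf b$ be $\mathbf a_-$ conjugated by the rotation through $\pi/2$. Then $\Psi=4\varphi_0(\mathbf a)+2\varphi_0(\mathbf b)$. Write $\mathbf a=e^\xi\mathbf a_0$ and $\mathbf b=e^\eta\mathbf b_0$ with $\det\mathbf a_0=\det\mathbf b_0=1$, and put
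$$\alpha=\tfrac12\operatorname{tr}\mathbf a_0,\quad\beta=\tfrac12\operatorname{tr}\mathbf b_0,\quad\kappa=\tfrac12\operatorname{tr}(\mathbf a_0^{-1}\mathbf b_0),\quad w=e^{-2\xi-\eta}.$$
Note that $\alpha,\beta,\kappa\ge1$. We have
$$\frac1\pi\int_0^{2\pi}\frac{t_-\otimes t_-}{\mathbf a_0[t_+]\,\mathbf b_0[t_+]}\,d\theta=\frac{\mathbf a_0+\mathbf b_0}{1+\kappa}.$$
Indeed, both sides are covariant under $SL_2(\mathbb R)$, and for $\mathbf a_0=I$ and diagonal $\mathbf b_0$ the integral is elementary. Thus (5.1) becomes
$$\dot\xi=w-1,\qquad\dot\eta=w\kappa-1,\qquad\dot{\mathbf a}_0=w\,\frac{\mathbf b_0-\kappa\mathbf a_0}{1+\kappa},\qquad\dot{\mathbf b}_0=w(\mathbf a_0-\kappa\mathbf b_0).$$
Since $\frac12\Psi=2\alpha+\beta-3+\xi^2+\frac12\eta^2$, we obtain
$$\tfrac12\dot\Psi=(2\xi+\eta)(w-1)-w(\kappa-1)\Big(\frac{\alpha+(2+\kappa)\beta}{1+\kappa}-\eta\Big).$$
The first term is never positive, and the last bracket is non-negative when $\eta\le1$. ∎

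Let $\mathcal K_s$ be the convex set of admissible $D\in\mathcal U$ with $\Psi(D)\le s$. Below, $s$ is always less than a small absolute constant, so that $\mathcal K_s$ lies well inside $\mathcal U$.

To express a quadratic form *in units $A$* means to evaluate it at $(A^{-1/2}P^1,A^{1/2}P^2)$. This change preserves (4.5), (4.9) and admissibility, and replaces $\lambda$ by $\lambda/A$ in (4.6).

**Definition 5.2.** Let $Q$ have side $\ell$, and use units $A(\ell)$. We call $Q$ *$s$-regular* if the diagonal blocks of $\hat{\mathbf A}_\pm(Q)$ form an element of $\mathcal K_s$. We call it *strongly $s$-regular* if $\hat{\mathbf A}_\pm(Q)\le D_\pm$ for some $D\in\mathcal K_s$.

### 5.2 Scales and typical squares

To a length $\ell$ we associate
$$A=A(\ell),\quad\tau=\lambda^{-2}A^3,\quad\varepsilon=\tau^{-1/12},\quad m=\lceil\tau^{5/6}\rceil,\quad h=\lceil\log^2\tau\rceil,\quad M=2^h .$$
Since $\tau\ge\lambda^{-2}$, we may assume that $\tau$ is large. Note that
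$$\log\ell\le C\tau,\qquad A\le\tau^{1/3},\qquad\lambda/A\le\tau^{-1/3}.$$
A quantity is *negligible* if it is $O(\tau^CM^{-c})$. It is then smaller than any fixed power of $1/\tau$.

Let $\ell_0=1$. Put $\ell_{n+1}=2^{m_n}\ell_n$ for even $n$ (a long step), and $\ell_{n+1}=M_n\ell_n$ for odd $n$ (a short step). Squares of side $\ell_n$ have *level* $n$.

Let $Q$ have level $n+1$, with cells of level $n$. We write $\ell=\ell_n$ and $\ell'=\ell_{n+1}$, and use the parameters associated with $\ell$. We attach to $Q$ the following test functionals of a function $u$.

- In all cases, $\operatorname{osc}_Qu$.
- In a short step, $\max_Q|u^c|$ and the entries of
$$\big\langle\vartheta(\tau^{-2}\operatorname{osc}_Tu)\,\hat{\mathbf A}^{12}_\pm(T;u)\big\rangle_Q.\tag{5.2}$$
Here the matrices are computed in the environment $u$, and $\vartheta$ is a fixed Lipschitz function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
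- In a long step, $\|u^c\|_4$, $\|u^c-\Pi u^c\|_2$ and $\|\Pi_Ju^c\|_2$. Here $\Pi$ projects the Fourier series on $Q$, with coefficients $\tilde u(k)=\langle ue_{-k}\rangle$, onto the band
$$\mathcal B=\big\{k\in\tfrac{2\pi}{\ell'}\mathbb Z^2:\ M^2/\ell'<|k|_\infty\le1/(M\ell)\big\}.$$
The operator $\Pi_J$ projects onto those $k\in\mathcal B$ with $\arg k\in J$, where $J$ runs over a partition of the circle into $\lceil1/\varepsilon\rceil$ equal arcs. By (4.1), these functionals have $\operatorname{Lip}_Q\le C$.

A square of level $0$ has only the first functional, and uses the parameters associated with $\ell_0$.

We call $Q$ *typical* if
$$|\Phi(y)-\gamma_y\Phi|\le h\operatorname{Lip}_Q\Phi$$
for each of its test functionals. By (4.1) and (4.4), a typical square satisfies $\operatorname{osc}_Qy\le\tau^2$.

In both steps we subtract $y_Q$ from $y$. This changes neither $\hat{\mathbf A}_\pm$ nor the law of $x$ under $\gamma_y$. We work in units $A$ and put $Y=\lambda y^c/A$. On a typical square, $\mathbf A$ and $\mathbf A^{-1}$ are then bounded by $\tau^C$.

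### 5.3 The short step

**Proposition 5.3.** *In a short step, suppose that $Q$ is typical and that all but a fraction $1/M$ of its cells are $s$-regular. Then $Q$ is strongly $(s+C\tau^{-1/4})$-regular.*

*Proof.* Telescoping (4.1) over $h$ dyadic scales shows that $\max|u^c|$ has Lipschitz constant at most $Ch$. It also gives $\gamma_y\max|x^c|\le Ch^{3/2}$, since there are $M^2$ cells. Hence
$$\max|Y|\le Ch^2\tau^{-1/3}\le\tau^{-1/4}.$$

The functional (5.2) is odd in $u$, so its $\gamma_y$-mean vanishes. Adding a function $w$ to $u$ changes the form $\hat{\mathbf A}_\pm(T;u)$ by a factor between $(1+\operatorname{osc}_Tw)^{-2}$ and $(1+\operatorname{osc}_Tw)^2$. By (4.1) and Lemma 4.2(i), each term of (5.2) therefore has $\operatorname{Lip}_T\le\tau^C$. The average has $\operatorname{Lip}_Q\le\tau^C/M$, and typicality shows that $\langle\hat{\mathbf A}^{12}_\pm(T)\rangle$ is negligible.

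Let $\bar D\in\mathcal K_s$ be the average of the diagonal blocks of the cells, with $I$ substituted on irregular cells. Lemma 4.2(ii) and (4.6) give
$$\hat{\mathbf A}_\pm(Q)[P]\le\langle\hat{\mathbf A}_\pm(T)[P^1,P^2+YP^1]\rangle\le\bar D_\pm[P]+C\tau^{-1/4}|P|^2.$$
Passing to units $A(\ell')$ costs only $O(h/\tau)$. ∎

### 5.4 The long step

**Proposition 5.4.** *In a long step, suppose that $Q$ is typical and that all but a fraction $1/M$ of its cells are strongly $s$-regular. Then $Q$ is $(s+C\tau^{-1/4})$-regular.*

*Proof.* Note that $\tau^{-1/4}=\varepsilon^3$. Put
$$\delta=\frac{\log(\ell'/\ell)}{4\pi\tau}.$$
Then $\delta$ is of order $\varepsilon^2$, and $A(\ell')=A\,(1+\delta+O(\delta^2))$.

On a strongly regular cell there is $D(T)\in\mathcal K_s$ with
$$\mathbf A_\pm(T)[P]\le\mathbf G_\pm(T)[P]:=\mathbf a_\pm(T)[P^1]+\mathbf c_\pm(T)[P^2+YP^1].$$
On the remaining cells set $D(T)=I$ and $\mathbf G_\pm(T)=\mathbf A_\pm(T)$. By Hölder's inequality, these cells make a negligible contribution to all the averages of $\mathbf G_\pm$ below. Let $\bar D=\langle D(T)\rangle\in\mathcal K_s$.

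*Step 1: reduction to a nearly homogeneous square.* Lemma 4.3 gives $\gamma_y\|x^c\|_4\le C\sqrt{m/A}$. By typicality,
$$\|Y\|_4\le C(\lambda/A)\big(\sqrt{m/A}+h\big)\le C\varepsilon.\tag{5.3}$$
Let $E$ be the quadruple of diagonal blocks of $\mathbf A_\pm(Q)$, and let $E'$ be the same quadruple in units $A(\ell')$. Then $|E'-E|\le C\varepsilon^2|E|$. By Lemma 4.2(ii) with $X=X'=P$, we have $E\le\bar D+C\varepsilon^2$. By Lemma 4.2(i), $E$ and $E'$ are admissible, so they lie in $\mathcal U$.

If $\Psi(E')\le s$ there is nothing to prove. Otherwise Lemma 5.1(i) gives
$$s-C\varepsilon^2\le\Psi(E)\le s-c\langle|D(T)-\bar D|^2\rangle-c|\bar D-E|+C\varepsilon^2 .$$
We may therefore assume that
$$\langle|D(T)-\bar D|^2\rangle+|\bar D-E|\le C\varepsilon^2.\tag{5.4}$$

*Step 2: $\bar D$ is nearly tight.* Let $P_\pm$ be unit vectors, each with one of its two components equal to zero. Let $X_\pm\in P_\pm+\mathcal F_\pm(Q)^2$ be the minimiser in $Q$. Let $X'_\pm$ be the field equal to the minimiser for $P_\pm$ in each cell. We omit the sign for the moment. By minimality,
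$$\langle\mathbf A[X-X']\rangle=\langle\mathbf A(T)[P]\rangle-\mathbf A(Q)[P].$$
Together with (5.3) and (5.4), this gives
$$\langle\mathbf A[X-X']\rangle+\langle(\mathbf G(T)-\mathbf A(T))[P]\rangle\le C\varepsilon^2.\tag{5.5}$$

Both $\mathbf AX$ and $\mathbf AX'$ are orthogonal to $\mathcal F_\pm(T)^2$. Pairing them with the cell minimisers for other constants shows that
$$\langle\mathbf AX'\rangle_T=\mathbf A(T)P,\qquad|\langle\mathbf A(X-X')\rangle_T|^2\le|\mathbf G(T)|\,\langle\mathbf A[X-X']\rangle_T .$$
Since $0\le\mathbf G(T)-\mathbf A(T)\le\mathbf G(T)$, we also have
$$|(\mathbf G(T)-\mathbf A(T))P|^2\le|\mathbf G(T)|\,(\mathbf G(T)-\mathbf A(T))[P].$$
Finally, $\|\mathbf G_\pm-\bar D_\pm\|_2\le C\varepsilon$ by (5.3) and (5.4). Hence (5.5) and Hölder's inequality yield
$$\|(\mathbf AX_\pm)^\flat-\bar D_\pm P_\pm\|_{4/3}\le C\varepsilon .$$

The components of $\mathbf AX_\pm-\bar D_\pm P_\pm$ are orthogonal to $\mathcal F_\pm(Q)$ and have $L^2$ norm at most $\tau^C$. By Lemma 4.4,
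$$\langle\chi_0\,\mathbf AX_+\cdot\Omega\mathbf AX_-\rangle=\langle\chi_0\rangle\,\bar D_+P_+\cdot\Omega\bar D_-P_-+O(\varepsilon).$$
By (4.5), the left side equals $\langle\chi_0X_+\cdot\Omega X_-\rangle$. Replace $X_\pm$ by $X'_\pm$ using (5.5), replace $\chi_0$ by $\chi_0^\flat$, and apply (4.9) in each cell. This gives $\langle\chi_0\rangle P_+\cdot\Omega P_-+O(\varepsilon)$. Comparing the two expressions, we find
$$|\bar{\mathbf a}_\pm\bar{\mathbf c}_\mp-I|\le C\varepsilon.\tag{5.6}$$

*Step 3: the spectrum of the environment.* We claim that
$$\|Y-\Pi Y\|_2^2\le\varepsilon^3,\tag{5.7}$$
and that for every $f\in C^1$ on the circle,
$$\sum_{k\in\mathcal B}|\tilde Y(k)|^2f(\arg k)=\frac\delta\pi\int_0^{2\pi}\frac{f(\theta)\,d\theta}{\bar{\mathbf a}_+[t_+]}+O(\varepsilon^3\|f\|_{C^1}).\tag{5.8}$$

Let $Z$ be the sum of the martingale differences of $x^c$ between the side lengths $M^2\ell$ and $\ell'/M^3$. Only $5h$ differences are omitted, so $\gamma_y\|x^c-Z\|_2\le Ch$ by (4.1) and (4.3).

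The function $Z$ is constant on squares of side $M^2\ell$. Shifts of length $O(M\ell)$ therefore change it by $O(M^{-1/2})\|Z\|_2$, which bounds its Fourier mass above the band. It has mean zero on squares of side $\ell'/M^3$, so by the Poincaré inequality its projection below the band has norm $O(M^{-1})\|Z\|_2$. Thus $\gamma_y\|x^c-\Pi x^c\|_2\le Ch$. Typicality gives $\|Y-\Pi Y\|_2\le Ch\tau^{-1/3}$, which implies (5.7).

Choose a cutoff $0\le\chi\le1$ which vanishes near the boundary of $Q$, equals $1$ at distance more than $\ell'/M$ from it, and satisfies $|\nabla\chi|\le CM/\ell'$. For $k\in\mathcal B$,
$$|\nabla\chi|\le C|k|/M,\qquad\ell|k|\le C/M.\tag{5.9}$$
Let $\xi(k)=\langle\chi(x-x_Q)e_{-k}\rangle$. We have
$$\chi(x-x_Q)-x^c=(\chi-1)(x-x_Q)+(x-x^\flat).$$
The first term is supported on a fraction $O(1/M)$ of $Q$, and the second has mean zero on every cell. By (4.4) and (5.9), replacing the Fourier coefficients of $x^c$ by $\xi(k)$ causes a negligible error in $L^2(\gamma_y;\ell^2(\mathcal B))$.

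For a lower bound, apply Lemma 4.2(iv) with $\phi=\chi e_k$. By (5.9), the functional $\xi(k)$ takes the value $1$ at $W$, up to a negligible error. By (5.3), the energy of $(W,V)$ is at most $(1+C\varepsilon^2)|Q|A\,\bar{\mathbf a}_+[k]$. Hence
$$\gamma_y|\xi(k)|^2\ge\frac{1-C\varepsilon^2}{|Q|A\,\bar{\mathbf a}_+[k]}.$$

For an upper bound, take $p=\bar{\mathbf a}_+k$ and $q=\chi e_{-k}\,p$. By (4.7), (5.9) and (5.6),
$$\gamma_y|\langle q\cdot\nabla x\rangle|^2\le\frac{(1+C\varepsilon)\,\bar{\mathbf a}_+[k]}{|Q|A}.$$
Put $w_\mu=(\chi(\cdot-\mathbf e_\mu)-\chi)(x-x_Q)$. Summation by parts gives
$$\langle q\cdot\nabla x\rangle=\big(\mathrm i\,\bar{\mathbf a}_+[k]+O(|k|^3)\big)\xi(k)+\sum_\mu p_\mu e^{\mathrm ik_\mu}\tilde w_\mu(k).$$
The last term contributes negligibly to $\xi$ in $L^2(\gamma_y;\ell^2(\mathcal B))$, since by Parseval's identity
$$\sum_{k\in\mathcal B}|k|^{-2}|\tilde w_\mu(k)|^2\le CM^{-2}\|x-x_Q\|_2^2 .$$

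We now sum both bounds over a sector. In each direction the band has logarithmic length $\log(\ell'/\ell)-3\log M$, and $h/m\le\varepsilon$. Therefore
$$\gamma_y\|\Pi_Jx^c\|_2^2=(1+O(\varepsilon))\frac{\log(\ell'/\ell)}{4\pi^2A}\int_J\frac{d\theta}{\bar{\mathbf a}_+[t_+]}.\tag{5.10}$$
The right side is at least $c\,\varepsilon m/A\ge c\tau^{5/12}$. By (4.3) and typicality, $\|\Pi_Jy^c\|_2$ differs from its square root by at most $Ch$, which is a relative error $O(\varepsilon)$. So $\|\Pi_Jy^c\|_2^2$ also satisfies (5.10). Multiplying by $\lambda^2/A^2$ and summing over $J$ proves (5.8).

*Step 4: test fields.* Let $\beta$ be a smooth real function with $\beta(\theta+\pi)=-\beta(\theta)$. With $\theta=\arg k$, define the real functions
$$F=\sum_{k\in\mathcal B}\tilde Y(k)\,\beta(\theta)t_\pm(\theta)\,e_k,\qquad\psi=\sum_{k\in\mathcal B}\tilde Y(k)\frac{\beta(\theta)}{\mathrm i|k|}\,e_k .$$
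Fourier projections onto squares, and smooth multipliers homogeneous of degree zero, are bounded on $L^4$ uniformly in $\ell'$. These are the theorems of M. Riesz and Mikhlin, transferred to the discrete torus (see [Gr]). So $\|F\|_4\le C\varepsilon$, with constants uniform over the choices of $\beta$ made below.

By (5.9), and by Hölder's inequality on $\{\chi\neq1\}$, the three fields $F$, $F^\flat$ and $\pm\nabla^\pm(\chi\psi)\in\mathcal F_\pm(Q)$ are at negligible $L^2$ distance from each other. Let $p\in\mathbb R^2$ be a unit vector. Lemma 4.2(ii) and Jensen's inequality in each cell show that, up to negligible errors,
$$\mathbf A_\pm(Q)[p,0]\le\langle\mathbf G_\pm(T)[p,F]\rangle,\qquad\mathbf A_\pm(Q)[0,p]\le\langle\mathbf G_\pm(T)[F,p]\rangle .$$

Expand the right sides. There are no terms of degree one in $(Y,F)$. In the terms of degree two, replacing $D(T)$ by $\bar D$ costs $O(\varepsilon^3)$, by (5.4) and the $L^4$ bounds. The term of degree four is $O(\varepsilon^4)$. Using Parseval's identity and (5.7), we obtain
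$$\begin{aligned}\mathbf A_\pm(Q)[p,0]&\le\bar{\mathbf a}_\pm[p]+\sum_{\mathcal B}|\tilde Y(k)|^2\,\bar{\mathbf c}_\pm[p+\beta t_\pm]+C\varepsilon^3,\\ \mathbf A_\pm(Q)[0,p]&\le\bar{\mathbf c}_\pm[p]+\sum_{\mathcal B}|\tilde Y(k)|^2\big(\beta^2\bar{\mathbf a}_\pm[t_\pm]+2\beta\,t_\pm\cdot\bar{\mathbf c}_\pm p\big)+C\varepsilon^3 .\end{aligned}$$
Choose $\beta=-t_\pm\cdot\bar{\mathbf c}_\pm p/\bar{\mathbf c}_\pm[t_\pm]$ in the first line, and $\beta=-t_\pm\cdot\bar{\mathbf c}_\pm p/\bar{\mathbf a}_\pm[t_\pm]$ in the second. The coefficients of $|\tilde Y(k)|^2$ become, respectively,
$$\frac{(t_\mp\cdot p)^2}{\bar{\mathbf c}_\pm^{-1}[t_\mp]}\qquad\text{and}\qquad-\frac{(t_\pm\cdot\bar{\mathbf c}_\pm p)^2}{\bar{\mathbf a}_\pm[t_\pm]}.$$
Applying (5.8) and passing to units $A(\ell')$ gives
$$E'\le\bar D+\delta\,\mathcal V(\bar D)+C\varepsilon^3 .$$
By Lemma 5.1 and (5.6), we conclude that
$$\Psi(E')\le\Psi(\bar D)+\delta\,d\Psi(\bar D)\mathcal V(\bar D)+C\varepsilon^3\le s+C\varepsilon^3.\qquad∎$$

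## 6. Fluctuations of the Gibbs measure

### 6.1 Lemmata

A square of level $0$ is *good* if it is typical. A square of level $n+1$ is *good* if it is typical and at most a fraction $1/M_n$ of its cells are not good. All other squares are *bad*.

**Lemma 6.1.** *For any set $\mathcal S$ of squares of level $n$, the $\nu$-probability that all of them are bad is at most $M_n^{-2|\mathcal S|}$.*

*Proof.* For each $Q\in\mathcal S$ choose a test functional and a sign, and normalise so that $\operatorname{Lip}_Q=1$. Distinct squares have disjoint sets of edges, so the sum has $\operatorname{Lip}_\Lambda\le|\mathcal S|^{1/2}$. There are at most $\tau$ choices for each square. By Lemma 4.1 and Chebyshev's inequality,
$$\nu(\text{no square of }\mathcal S\text{ is typical})\le p_1^{|\mathcal S|},\qquad p_1=\tau e^{-h^2/12}.$$
This proves the case $n=0$.

Assume the result at level $n$, and let $\mathcal S$ have level $n+1$. Each of its squares has $N\ge M^2$ cells. By the induction hypothesis, the probability that each contains more than $N/M$ bad cells is at most $p_2^{|\mathcal S|}$, where
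$$p_2=\binom N{N/M}M^{-2N/M}\le(e/M)^M .$$
Split $\mathcal S$ according to the reason for being bad, and use the Cauchy–Schwarz inequality. The required probability is at most $(\sqrt{p_1}+\sqrt{p_2})^{|\mathcal S|}$. Since $h_{n+1}\le2h_n$, we have $\sqrt{p_1}+\sqrt{p_2}\le M_{n+1}^{-2}$. ∎

**Lemma 6.2.** *Let $T$ have even level, with associated parameters $A$ and $M$. With probability at least $1-M^{-2}$,*
$$\hat{\mathbf A}_\pm(T)\le(1+C\lambda^{1/12})\operatorname{diag}(AI,A^{-1}I).\tag{6.1}$$
*Moreover,*
$$\nu|\hat{\mathbf A}_\pm^{11}(T)|^2\le CA^2,\qquad\nu|\hat{\mathbf A}_\pm^{22}(T)|^2\le CA^{-2}.\tag{6.2}$$

*Proof.* On a typical square of level $0$ we have $\operatorname{osc}y\le Ch$, so $\hat{\mathbf A}_\pm\le(1+C\lambda h)I$. Such a square is strongly $C\tau_0^{-1/4}$-regular.

We have $\tau_{n+2}\ge\tau_n+c\tau_n^{5/6}$, so that $\tau_{2n}^{1/6}\ge\tau_0^{1/6}+cn$. Consequently
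$$\sum_n\tau_n^{-1/4}\le C\tau_0^{-1/12}=C\lambda^{1/6}.$$
For small $\lambda$ we may therefore apply Propositions 5.4 and 5.3 alternately, at every level. It follows that each good square of even level is strongly $C\lambda^{1/6}$-regular. Now (6.1) follows from Lemmas 5.1(ii) and 6.1.

By (4.4) and the symmetry between $x$ and $y$, each fixed moment of $\operatorname{osc}_Ty$ is at most $\tau^C$. By Lemma 4.2(i), the bad event makes a negligible contribution to (6.2). ∎

### 6.2 Proof of Theorem 3.1

Let $r=2\pi/|k|$. Let $n$ be the largest even integer with $M_n\ell_n\le r$, or $n=0$ if there is none. Tile $\Lambda$ by cells of level $n$, and use the parameters associated with $\ell=\ell_n$. Since $\log(r/\ell)\le Cm$, we have $A(r)=A(1+O(\varepsilon^2))$, where $\varepsilon\le\lambda^{1/6}$. Either $\ell|k|\le C/M$, or the cells are single sites.

For the upper bound take $q=L^{-1}\nabla e_{-k}$. Then
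$$\sum q\cdot\nabla x=\omega(k)\hat x(k),\qquad|q|_\Lambda^2=\omega(k),\qquad|q-q^\flat|_\Lambda\le C\sqrt{\omega(k)}/M .$$
Squaring (4.7), taking expectations and using Lemma 6.2, we get
$$\omega(k)\,\nu|\hat x(k)|^2\le(1+C\lambda^{1/12})/A .$$

For the lower bound let $\ell'$ be the power of two in $[M^2r,2M^2r)$. If $\ell'\le L/2$, tile $\Lambda$ by squares $Q$ of side $\ell'$, each with a cutoff $\chi$ as in Step 3 above. Otherwise take $Q=\Lambda$ and $\chi=1$. In both cases $|\nabla\chi|\le C|k|/M$.

In each $Q$ apply Lemma 4.2(iv) to $\phi=\chi e_k$, and let $(W,V)$ be the sum of the resulting pairs. We have $|\nabla\phi|^2\le(1+C/M)\,\omega(k)$. Each fixed moment of $K$ is at most $\tau^C$, so the error terms of that lemma, and the contribution of bad cells, are negligible in expectation. Moreover, Lemma 4.3, (6.2) and the symmetry between $x$ and $y$ give
$$\frac{\lambda^2}{A^2}\,\nu\|y^c\|_2^2\le C\varepsilon^2 .$$
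Thus (6.1) yields
$$\nu\sum\mathbf A[\nabla W,\nabla V]\le(1+C\lambda^{1/12})L^2A\,\omega(k),$$
while $\nu\langle We_{-k}\rangle_\Lambda=1$ up to a negligible error. Apply (4.8) with $f=L^{-1}e_{-k}$, followed by the Cauchy–Schwarz inequality under $\nu$. We obtain
$$A\,\omega(k)\,\nu|\hat x(k)|^2\ge1-C\lambda^{1/12}.\qquad∎$$

### 6.3 Proof of Corollary 3.2

The law of $\nabla x$ is translation invariant, so
$$\nu(x_i-x_j)^2=L^{-2}\sum_{k\ne0}|e_k(i-j)-1|^2\,\nu|\hat x(k)|^2 .$$
Uniformly in $R\ge1$, the usual estimate for the planar Green function gives
$$L^{-2}\sum_{|k|\ge2\pi/R}\frac{|e_k(i-j)-1|^2}{\omega(k)}=\frac1\pi\log\min(r,R)+O(1).$$
Integrate this against the probability measure $-d(1/A(R))$ on $[1,\infty)$, and note that
$$\frac1\pi\int_1^r\frac{dR}{R\,A(R)}=\frac2{\lambda^2}\big(A(r)^2-1\big).$$
Theorem 3.1 then gives the first assertion. The lower bound for $d$ follows from it.

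It remains to bound the vertical coordinate $\zeta_{ij}$. Let $q$ be the unit electric current from $i$ to $j$, so that $\sum q\cdot\nabla u=u_j-u_i$. Let $\rho$ be one plus the distance to $\{i,j\}$, and let $\sigma=\rho^{-1}\min(1,r/\rho)$. The standard gradient bounds for the Green function give $|q|\le C\sigma$ and $|\nabla q|\le C\sigma/\rho$.

Tile $\Lambda$ by the maximal squares $T$ of even level $n$ for which $n=0$ or $M_n\ell_n\le\min_T\rho$. On such a square, $A(\ell_n)$ is comparable to $A(\rho)$, and $|q-q^\flat|\le C\sigma/M_n$. By (4.7), (6.2) and Minkowski's inequality,
$$\big\|\gamma_y(x_i-x_j)^2\big\|_{L^2(\nu)}\le C\sum\frac{\sigma^2}{A(\rho)}\le C\lambda^{-2}A(r)^2 .$$
By conditional Gaussianity and symmetry, for every pair of sites at distance $r$,
$$\|y_i-y_j\|_{L^4(\nu)}^2\le C\lambda^{-2}A(r)^2 .$$

Put $b=(y_i+y_j)/2$. In view of (4.2), apply Lemma 4.2(iii) to the pair $(\lambda bq,q)$. By (4.6), the term belonging to $T$ is at most
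$$2|T|\big(\hat{\mathbf A}_-^{11}(T)[q_T]+\lambda^2(y_T-b)^2\,\hat{\mathbf A}^{22}_-(T)[q_T]\big).$$
The $L^4$ bound gives $\lambda^2\|y_T-b\|_{L^4(\nu)}^2\le CA(r+\rho)^2$, and the same holds for $y^*-b$ in the error term. With (6.2) we obtain
$$\lambda^2\,\nu\zeta_{ij}^2\le C\sum\sigma^2\frac{A(r+\rho)^2}{A(\rho)}\le C\lambda^{-2}A(r)^4 .$$
Therefore
$$\nu\,d(g_i,g_j)^2\le C\,\nu\big((x_i-x_j)^2+(y_i-y_j)^2+|\zeta_{ij}|\big)\le C\lambda^{-2}A(r)^2 .$$
When $\log r\ge\lambda^{-2}$, the right side is comparable to $(\lambda^{-1}\log r)^{2/3}$. ∎
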